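\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\rev}{\ensuremath{\text{\rm\sc Rev}}}

\title{Selling Two Goods Optimally Is as Hard as Linear Programming}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that revenue maximization for one additive buyer and two i.i.d.\ goods is a universal linear program. Every polytope is affinely isomorphic to the set of all optimal mechanisms for some finitely supported distribution, which can be constructed efficiently and is regular in the discrete sense. As a result, computing the optimal revenue and deciding whether pure bundling is optimal are P-complete, and a strongly polynomial algorithm for two goods would give one for all linear programs. Finding the smallest optimal menu is NP-hard. We also show, with no complexity assumption, that no bounded nesting of sums, maxima, arithmetic and Myerson-type ironing steps can express the optimal revenue. Finally, for smooth positive densities, every convex function appears approximately, after rescaling, as a piece of the optimal utility function.
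\end{abstract}

\section{Introduction}

The revenue-maximizing way to sell one good is given by a formula. One computes virtual values, irons them if they are not monotone, and allocates accordingly~\cite{Myerson}. Nothing comparable is known for two goods, even with a single additive buyer whose two values are independent. It is a central question of multidimensional mechanism design whether such a solution exists.

There have been reasons for hope. Under the hazard condition of McAfee and McMillan~\cite{MM}, the seller only needs lotteries that contain one of the two goods with certainty~\cite{Pavlov}. Duality has produced exact solutions for many families of distributions~\cite{MV06,DDT17,TSN}, and ironing solves the FedEx problem, which lies between one and two dimensions~\cite{FGKK}. Giannakopoulos and Koutsoupias~\cite{GK} gave closed formulas for two independent goods under analytic conditions on the densities. They left the case of arbitrary distributions open, and expected that a suitable ironing procedure would extend their method to it.

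The known negative results do not decide the matter. Computing an optimal mechanism is $\#$P-hard~\cite{DDT14}, and finding the best menu of a given size is NP-hard~\cite{DHN}, but both proofs use an unbounded number of goods. Lahr and Niemeyer~\cite{LN}, extending Manelli and Vincent~\cite{MV07}, show that uniquely optimal mechanisms are dense among all mechanisms, but they allow correlated values. For two i.i.d.\ goods, optimal mechanisms can be non-monotone~\cite{HR} and can need infinite menus~\cite{DDT17,Gon}, but these features are compatible with a closed form. Moreover, independence is a strong restriction. With $N$ possible values per good there are $N^2$ types and only $O(N)$ parameters, and selling two i.i.d.\ goods separately always earns about $78\%$ of the optimum~\cite{GH}.

\paragraph{Our contribution}
We show that the two-good i.i.d.\ problem contains every linear program. Given a system of linear constraints, we construct a distribution whose optimal mechanisms are in affine bijection with the solutions of the system, whenever there are any (Theorem~\ref{th:main}). The distribution has polynomially many atoms and increasing virtual values, so selling a single good would require no ironing at all. This has three kinds of consequences.

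The first is computational (Sect.~\ref{sec:complexity}). The optimal revenue is P-complete, and it can be computed in strongly polynomial time if and only if all linear programs can, which is Smale's ninth problem~\cite{Smale}. The optimality of pure bundling, for which many conditions have been sought~\cite{MV06,MHJ,DDT17,HH}, is P-complete to decide. Minimizing the menu size~\cite{HN19} of an optimal mechanism is NP-hard. We know of no earlier hardness result for these problems with a fixed number of goods.

The second concerns closed forms (Theorem~\ref{th:depth}). For a distribution with $N$ atoms, Myerson's solution, ironing included, is an arithmetic circuit of polynomial size and depth $O(\log N)$. For two i.i.d.\ goods, every circuit of polynomial size needs depth $\Omega(N^{1/4})$. In this precise sense the general two-good problem has no solution of the kind hoped for in~\cite{GK}.

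The third is structural (Theorem~\ref{th:smooth}). For smooth positive densities on $[0,1]$, the optimal utility function can look like any prescribed convex function on a small parallelogram. This is a local counterpart, for i.i.d.\ values, of the theorem of~\cite{LN}.

These results are about exact optimality. The structure that we build lives at a small scale, and pure bundling is nearly optimal for all our distributions. Also, regularity is meant in the discrete sense, and the densities obtained by smoothing our distributions are not regular. Whether regular \emph{densities} admit a closed form remains open.

\paragraph{Techniques}
The main difficulty is that the probabilities of the types cannot be chosen one by one. We avoid it by placing all the interesting types in a very thin band along a line $x+y=S$. Inside the band we control each probability separately. Every other type that independence forces on us lies outside the band, where it either buys the bundle or buys nothing. The tight incentive constraints make the optimal mechanism a lottery over curved bundle prices, whose curvatures must cancel. This cancellation encodes linear equations. Optimality is certified by a dual flow in the sense of Cai, Devanur and Weinberg~\cite{CDW}. We choose the flow first, as a random walk, and then read the distribution off it.

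The idea of ruling out Myerson-type characterizations through complexity is due to Gopalan, Nisan and Roughgarden~\cite{GNR}, who applied it to other problems. Universality theorems of the same form as ours are known for two-commodity flows~\cite{Itai} and three-way transportation polytopes~\cite{DO}.

\subsection{Model and Notation}

A \emph{type} is a pair $z=(x,y)$ of values drawn independently from a distribution $F$. We write $|z|=x+y$ and $\bar z=(y,x)$, and call $\bar z$ the \emph{mirror image} of $z$. Unless we say otherwise, $F$ has finite support and mass function $f$, and $\PP(z)=f(x)f(y)$. Rescaling all values changes nothing, so all our distributions can be moved into $[0,1]$.

A \emph{mechanism} gives each type $z$ an allocation $a(z)\in[0,1]^2$ and a payment $p(z)$. We identify this \emph{menu entry} with the affine function $\ell_z(w)=a(z)\cdot w-p(z)$, and write $u(z)=\ell_z(z)$ for the buyer's utility. We require
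\[
\ell_z(w)\le u(w)\quad\text{(IC)}\qquad\text{and}\qquad u(z)\ge0\quad\text{(IR)}
\]
for all types $z,w$. The mechanisms form a polyhedron, and $\rev(F)$ is the maximum of $\sum_z\PP(z)p(z)$ over it. A mechanism extends to all of $\R_+^2$ by offering its entries as a menu, so nothing is lost by defining it only on the support. Its \emph{menu size} is the number of distinct nonzero entries.

If $v$ is an atom of $F$ and $v^+$ is the next one, the \emph{virtual value} of $v$ is
\[
v-(v^+-v)\frac{1-F(v)}{f(v)}.
\]
The virtual value of the largest atom is the atom itself. As usual for discrete distributions (see e.g.~\cite{CDW}), $F$ is \emph{regular} if its virtual values are increasing.

When passing to densities we use a theorem of Hart and Nisan~\cite{HN25}: the square roots of the optimal revenues of two distributions of types differ by at most the square root of their Wasserstein distance, taken with respect to the $\ell_1$ norm.

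\section{Universality}

We consider polytopes of the form
\begin{equation}\label{eq:Q}
Q=\{\zeta\in\R^d_+ : A\zeta=b\},\qquad A\in\R^{m\times d},\qquad\text{with first equation }\textstyle\sum_k\zeta_k=1.
\end{equation}
Every polytope is affinely isomorphic to one of these, as one sees by adding slack variables and rescaling. The whole of this section is the proof of the following result.

\begin{theorem}\label{th:main}
For every system~\eqref{eq:Q} there are a regular distribution $F$ with $(m+1)(d+2)$ atoms and a number $R\ge\rev(F)$ such that the set of mechanisms with revenue $R$ is affinely isomorphic to $Q$. In particular, $\rev(F)=R$ if and only if $Q\neq\emptyset$, and in that case the set of all optimal mechanisms is a copy of $Q$. Each coordinate $\zeta_k$ is twice a difference of allocation probabilities. For rational data, $F$ and $R$ can be computed in strongly polynomial time, and also in NC.
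\end{theorem}

\subsection{Partitioning of the Valuation Space}

Fix integers $m\ge1$ and $n\ge2$, and put
\[
S=2000,\qquad \Delta=c/m^2,\qquad \eta=\Delta^3,
\]
where $c>0$ is a sufficiently small absolute rational constant. The constants hidden in $O(\cdot)$ are absolute and do not depend on $c$. Thus $O(m\Delta)$ and $O(m^2\Delta)$ are as small as we please.

\begin{definition}
An \emph{array} is a family $h=(h_{k,r})$, $1\le k\le n$, $0\le r\le m$, such that $0\le h_{1,r}<\dots<h_{n,r}\le1$ and $h_{n,r}\le h_{n,0}$ for all $r$. It is \emph{nearly uniform} if $|(n+1)h_{k,r}-k|\le\Delta$ for all $k,r$.
\end{definition}

Given an array, the atoms of our distribution are
\[
x_0=999,\qquad x_r=1000-(m-r+\tfrac12)\Delta\quad(1\le r\le m),\qquad y_{k,r}=S-x_r+\eta h_{k,r}.
\]
In increasing order, these are $x_0,\dots,x_m$, followed by the clusters $y_{\cdot,m},\dots,y_{\cdot,0}$. The types fall into three classes.
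\begin{itemize}
\item The \emph{band types} are $z_{k,r}=(x_r,y_{k,r})$ and their mirror images. They satisfy $S\le|z|\le S+\eta$. We call them \emph{lottery types} if $k<n$ and \emph{top types} if $k=n$.
\item The \emph{low types} are all pairs $(x_r,x_j)$, together with the pairs $(x_r,y_{k,j})$ with $r<j$ and their mirror images. They satisfy $|z|\le S-\Delta+\eta$.
\item The \emph{high types} are all the others. They satisfy $|z|\ge S+\Delta$.
\end{itemize}
The top and high types together are the \emph{bundle types}.

Put $z_{k,m+1}=\bar z_{k,m}$. The \emph{successors} of a lottery type $z_{k,r}$ are $z_{k+1,r}$, $z_{k,r+1}$ and $z_{k+1,r+1}$. These four points span a trapezoid, the \emph{cell} of $z_{k,r}$. The successors of $\bar z_{k,r}$ are the mirror images of those of $z_{k,r}$.

\begin{definition}
A mechanism is \emph{tight} if
\begin{enumerate}
\item[(T1)] $u(z_{1,r})=u(\bar z_{1,r})=0$ for all $r$;
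\item[(T2)] $\ell_z(w)=u(w)$ whenever $w$ is a successor of a lottery type $z$;
\item[(T3)] every bundle type receives both goods with probability $1$;
\item[(T4)] every low type receives nothing and pays nothing.
\end{enumerate}
\end{definition}

We first find all tight mechanisms. Let $h_k(\cdot)$ be the piecewise linear function with $h_k(x_r)=h_{k,r}$ that is constant on $[x_m,\infty)$. For a probability vector $\xi\in\R^n_+$ put
\[
B_l=\sum_{k\le l}\xi_k,\qquad g_l=\sum_{k\le l}\xi_kh_k,
\]
and define
\[
\Xi(h)=\{\xi : g_1,\dots,g_{n-1}\text{ are concave on }[x_0,\infty)\text{ and }g_n\text{ is constant}\}.
\]
With $g_l'$ denoting the right derivative, let
\[
\ell_{l,r}(x,y)=B_l\,(x+y-S)-\eta\left[g_l(x_r)+g_l'(x_r)(x-x_r)\right].
\]
Let $M_\xi$ give the entry $\ell_{l,r}$ to $z_{l,r}$, the mirrored entry to $\bar z_{l,r}$, the entry $\ell_{n,0}$ to the high types, and the zero entry to the low types. The map $\xi\mapsto M_\xi$ is linear. It is injective, since $z_{l,0}$ receives the second good with probability $B_l$.

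\begin{lemma}\label{lem:tight}
The tight mechanisms are exactly the $M_\xi$ with $\xi\in\Xi(h)$.
\end{lemma}
\begin{proof}
Let $\xi\in\Xi(h)$. Each $g_l$ is concave and eventually constant, hence nondecreasing, and $g_l'\le B_l/\Delta$. So the allocation $(B_l-\eta g_l'(x_r),B_l)$ of $\ell_{l,r}$ lies in $[0,1]^2$, and it equals $(1,1)$ for $l=n$. By concavity and monotonicity, for $x,y\ge x_0$ the maximum of the functions $\ell_{l,0},\dots,\ell_{l,m}$ and their mirror images is $B_l(x+y-S)-\eta g_l(\min\{x,y\})$. Since $h_1<\dots<h_n$, the upper envelope of the whole menu, including the zero entry, is
\begin{equation}\label{eq:envelope}
u_\xi(x,y)=\sum_{k=1}^n\xi_k\max\left\{0,\;x+y-S-\eta h_k(\min\{x,y\})\right\}.
\end{equation}
This function vanishes at the low types and at the types in (T1). It equals $\ell_{n,0}$ at the bundle types, and it equals $\ell_{l,r}$ on the cell of $z_{l,r}$. Hence every type gets a best entry, and $M_\xi$ is a tight mechanism.

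Conversely, consider a tight mechanism and let $k<n$. For $r<m$, the entries of $z_{k,r}$ and of $z_{k,r+1}$ both agree with $u$ at $z_{k,r+1}$ and $z_{k+1,r+1}$. These two points differ only in $y$, so the two entries have the same coefficient of $y$. Call this coefficient $B_k$; it does not depend on $r$.

The entries of $z_{k,m}$ and $\bar z_{k,m}$ agree with $u$ at the same four points, so they coincide. If $u(z_{k,m})=u(\bar z_{k,m})$, then this common entry has equal coefficients, and therefore $u(z_{k+1,m})=u(\bar z_{k+1,m})$. By (T1) and induction, both coefficients equal $B_k$ for every $k<n$. In particular the mirrored half of the band has the same numbers $B_k$, and it is enough to treat the types $z_{k,r}$.

Put $B_0=0$ and $B_n=1$. By (T3) and IC between $z_{k,0}$ and $z_{k+1,0}$, the sequence $B_k$ is nondecreasing. So $\xi_k=B_k-B_{k-1}$ defines a probability vector. By (T1) and (T2),
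\[
u(z_{l,r})=\eta\sum_{k<l}B_k(h_{k+1,r}-h_{k,r})=\eta\left(B_lh_{l,r}-g_l(x_r)\right).
\]
Thus for $l<n$ the function $\ell_{l,r}$ agrees with $u$ at $z_{l,r}$ and at its successors, and so it is the entry of $z_{l,r}$. By IC, all bundle types pay the same price. The type $z_{n,r}$ pays $S+\eta g_n(x_r)$, so $g_n$ is constant. Finally, for $l<n$ and $r<m$, the constraint $\ell_{l,r+1}(z_{l,r})\le u(z_{l,r})$ says that $g_l'(x_{r+1})\le g_l'(x_r)$. Hence $\xi\in\Xi(h)$ and the mechanism is $M_\xi$.
\end{proof}

\subsection{The Distribution}\label{sec:distribution}

We now choose probabilities for which the tight mechanisms are optimal. For a lottery type $z=z_{k,r}$ let $\delta_{k,r}=y_{k+1,r}-y_{k,r}$, and define $\lambda_{k,r}$ and $\nu_{k,r}$ by the vector equation
\begin{equation}\label{eq:radial}
z=\nu_{k,r}(z_{k+1,r}-z)+\lambda_{k,r}(z_{k,r+1}-z)+\lambda_{k,r}(z_{k+1,r+1}-z).
\end{equation}
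Its first coordinate gives
\[
\lambda_{k,r}=\frac{x_r}{2(x_{r+1}-x_r)}\quad(r<m),\qquad \lambda_{k,m}=\frac{x_m}{2\Delta+\eta(h_{k,m}+h_{k+1,m})},
\]
so $0<\lambda_{k,r}\le500/\Delta$. The sum of its coordinates gives
\begin{equation}\label{eq:nu}
\nu_{k,r}\delta_{k,r}=|z_{k,r}|-\lambda_{k,r}\left(|z_{k,r+1}|+|z_{k+1,r+1}|-2|z_{k,r}|\right)=S+O(\Delta^2).
\end{equation}
So all coefficients in~\eqref{eq:radial} are positive. We write $\lambda_{zw}$ for the coefficient of the successor $w$, use the same coefficients for $\bar z$, and put $\lambda_{zw}=0$ for all other pairs of band types. Let $\Lambda_z=\sum_w\lambda_{zw}$, which is zero for top types. For $k<n$ we have
\[
\Gamma_{k,r}:=\delta_{k,r}(1+\Lambda_{z_{k,r}})=S+O(\Delta^2).
\]

Consider the following random walk on the band types. A particle at $z$ stops with probability $1/(1+\Lambda_z)$, and moves to $w$ with probability $\lambda_{zw}/(1+\Lambda_z)$. We start a mass $\sigma_r$ of particles at each of $z_{1,r}$ and $\bar z_{1,r}$, where
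\[
\sigma_r=\frac{\Delta}{20(1+r/m)}\qquad(1\le r\le m)
\]
and $\sigma_0\in[0,1]$ will be fixed shortly. Let $\pi(z)$ be the mass that stops at $z$. Then $\pi(\bar z)=\pi(z)$, and $V(z)=(1+\Lambda_z)\pi(z)$ is the expected number of visits to $z$, weighted by mass. If $\sigma(w)$ denotes the mass that starts at $w$, then $\pi$ is the unique solution of
\begin{equation}\label{eq:balance}
(1+\Lambda_w)\pi(w)=\sigma(w)+\sum_z\pi(z)\lambda_{zw},
\end{equation}
and $\sum_z\pi(z)=2\sum_r\sigma_r$.

At $z_{k,r}$, a particle fails to move to $z_{k+1,r}$ with probability $(1+2\lambda_{k,r})\delta_{k,r}/\Gamma_{k,r}=O(\delta_{k,r}/\Delta)$. Since $\sum_k\delta_{k,r}\le\eta$, all but $O(\Delta^2)$ of the mass moves straight up to a top type. The index $k$ never decreases, so a particle returns to a type that it has visited with probability at most $1/2$. Therefore
\begin{equation}\label{eq:visits}
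V_{k,r}:=V(z_{k,r})=\sigma_r+O(\Delta^2),\qquad \pi(z_{k,r})=V_{k,r}\delta_{k,r}/\Gamma_{k,r}\quad(k<n).
\end{equation}

Define the probabilities by
\begin{gather*}
f(x_0)=0.0012,\qquad f(x_r)=\frac{\Delta}{400}\quad(r\ge1),\qquad f(y_{k,r})=\frac{\pi(z_{k,r})}{f(x_r)}\quad(k<n),\\
f(y_{n,1})=0.2,\qquad f(y_{n,r})=\frac{\Delta}{100\left(1+(r-\frac12)/m\right)}\quad(r\ge2),
\end{gather*}
and give the remaining mass to the largest atom $y_{n,0}$. Then $\PP(z)=\pi(z)$ for every lottery type $z$. By~\eqref{eq:visits}, $\sum_{k<n}f(y_{k,r})=O(\eta)$ for each $r$. So the atoms other than $x_0$, $y_{n,1}$ and $y_{n,0}$ have total mass $O(m\Delta)$, and
\[
f(y_{n,0})=0.7988+O(m\Delta).
\]
Thus $F$ is a small perturbation of a fixed distribution on $\{999,1000,1001\}$.

It remains to fix $\sigma_0$. We require
\begin{equation}\label{eq:sigma}
2\sum_{r=0}^m\sigma_r+\PP(\text{low types})=1.
\end{equation}
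A low type has at most one coordinate of the form $y_{k,r}$, and this coordinate is never $y_{n,0}$. Hence $\PP(\text{low types})$ is a nondecreasing affine function of $\sigma_0$. It equals $0.0012^2+2\cdot0.0012\cdot0.2+O(m\Delta)$ throughout $[0,1]$. So~\eqref{eq:sigma} is a linear equation with a unique solution
\[
\sigma_0=\sigma^*+O(m\Delta),\qquad \sigma^*=0.49975928.
\]
All values of $\pi$ and $f$ are now positive. Since $\sum_z\pi(z)=2\sum_r\sigma_r$, equation~\eqref{eq:sigma} gives
\begin{equation}\label{eq:mass}
\PP(\text{bundle types})=\sum_{z\text{ top}}\pi(z).
\end{equation}
We call this distribution $F_h$. The next lemma is a calculation, which we give in Appendix~\ref{app:regular}.

\begin{lemma}\label{lem:regular}
If $h$ is nearly uniform, then the virtual values of $F_h$ are strictly increasing.
\end{lemma}

\subsection{Dual Solution and Optimality}

\begin{lemma}\label{lem:dual}
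For every array $h$, every mechanism for $F_h$ has revenue at most
\[
R_h=\sum_{z\text{ top}}\pi(z)\,|z|,
\]
with equality if and only if it is tight.
\end{lemma}
\begin{proof}
We bound the payments of the three groups of types separately.

\emph{Lottery types.} By~\eqref{eq:radial} and IC,
\begin{equation}\label{eq:lottery}
p(z)=a(z)\cdot z-u(z)=\sum_w\lambda_{zw}\left(\ell_z(w)-u(z)\right)-u(z)\le\sum_w\lambda_{zw}u(w)-(1+\Lambda_z)u(z).
\end{equation}
Multiply by $\PP(z)=\pi(z)$, sum, and use~\eqref{eq:balance}. This gives
\begin{equation}\label{eq:lotterysum}
\sum_{z\text{ lottery}}\PP(z)p(z)\le\sum_{z\text{ top}}\pi(z)u(z)-\sum_{r=0}^m\sigma_r\left(u(z_{1,r})+u(\bar z_{1,r})\right).
\end{equation}

\emph{Bundle types.} Let $t=z_{n,0}$ and $q=|t|-\frac12(u(t)+u(\bar t))$, and put $e(z)=(1,1)-a(z)\ge0$. For a bundle type $w$ we have $p(w)=|w|-e(w)\cdot w-u(w)$, and IC gives $u(w)\ge\frac12(\ell_t(w)+\ell_{\bar t}(w))$. Hence
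\begin{equation}\label{eq:bundle}
p(w)\le q-e(w)\cdot w+\tfrac12e(t)\cdot(w-t)+\tfrac12e(\bar t)\cdot(w-\bar t).
\end{equation}
For a top type $z$ let $\gamma_z=(|t|-|z|)/2\in[0,\eta/2]$. The point $z+(\gamma_z,\gamma_z)$ equals $\mu t+(1-\mu)\bar t$ for some $\mu\in[0,1]$. Evaluating $\ell_z$ there and using IC gives $u(z)+\gamma_z(2-|e(z)|)\le\mu u(t)+(1-\mu)u(\bar t)$. Adding the same inequality for $\bar z$, we get
\begin{equation}\label{eq:top}
u(z)+u(\bar z)\le2(|z|-q)+\gamma_z\left(|e(z)|+|e(\bar z)|\right).
\end{equation}
Sum~\eqref{eq:bundle} with weights $\PP(w)$, and~\eqref{eq:top} with weights $\pi(z)$ over the pairs $\{z,\bar z\}$. The terms in $q$ cancel by~\eqref{eq:mass}, and we obtain
\begin{equation}\label{eq:bundlesum}
\sum_{w\text{ bundle}}\PP(w)p(w)+\sum_{z\text{ top}}\pi(z)u(z)\le R_h-\sum_{w\text{ bundle}}\kappa(w)\cdot e(w)
\end{equation}
for certain vectors $\kappa(w)$. We claim that all their coordinates are positive.

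For a high type, $\kappa(w)=\PP(w)w$. For a top type other than $t$ and $\bar t$, $\kappa(z)=\PP(z)z-\pi(z)(\gamma_z,\gamma_z)$. This is positive because $\PP(z)\ge\Delta^2/80000$, while $\pi(z)\gamma_z=O(\Delta^4)$. Finally,
\[
\kappa(t)=\PP(t)\,t-\tfrac12\sum_{w\text{ bundle}}\PP(w)(w-t).
\]
Its second coordinate is positive, since $y_{n,0}$ is the largest atom. Its first coordinate is at least
\[
\PP(t)x_0-\tfrac12\sum_vf(v)(v-x_0)=0.0012\cdot0.7988\cdot999-\tfrac12(0.2+2\cdot0.7988)+O(m\Delta)>0.05 .
\]
The case of $\bar t$ is symmetric.

\emph{Low types.} Let $o=z_{1,0}$. For a low type $w$ put $\rho=|o|/|w|>1$. Both coordinates of $\rho w$ are at least $x_0$, so $\rho w=\mu o+(1-\mu)\bar o$ for some $\mu\in[0,1]$. By IR, $\ell_w(\rho w)=\rho u(w)+(\rho-1)p(w)\ge(\rho-1)p(w)$. By IC and $|o|\ge S$,
\begin{equation}\label{eq:low}
p(w)\le\frac{|w|}{S-|w|}\left(\mu u(o)+(1-\mu)u(\bar o)\right).
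\end{equation}
By symmetry, it follows that
\begin{equation}\label{eq:lowsum}
\sum_{w\text{ low}}\PP(w)p(w)\le\frac K2\left(u(o)+u(\bar o)\right),\qquad K=\sum_{w\text{ low}}\PP(w)\frac{|w|}{S-|w|}.
\end{equation}
The type $(x_0,x_0)$ contributes $0.0012^2\cdot999<0.002$ to $K$. The other low types with a coordinate $x_0$ have $|w|=1999+O(m\Delta)$, and they contribute $2\cdot0.0012\cdot0.2\cdot1999+O(m\Delta)<0.96$. The remaining low types involve none of $x_0$, $y_{n,1}$, $y_{n,0}$. They have total probability $O(m^2\Delta^2)$ and satisfy $S-|w|\ge\Delta/2$, so they contribute $O(m^2\Delta)$. Hence $K<0.97$, and $K/2<\sigma_0$.

Adding~\eqref{eq:lotterysum}, \eqref{eq:bundlesum} and~\eqref{eq:lowsum}, the revenue is at most
\[
R_h-\sum_{w\text{ bundle}}\kappa(w)\cdot e(w)-\left(\sigma_0-\tfrac K2\right)\left(u(o)+u(\bar o)\right)-\sum_{r\ge1}\sigma_r\left(u(z_{1,r})+u(\bar z_{1,r})\right)\le R_h .
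\]
Suppose that the revenue equals $R_h$. Then (T1) and (T3) hold, and~\eqref{eq:lottery} and~\eqref{eq:low} are equalities. The former gives (T2). The latter gives $p(w)=0$ for every low type, and then $\rho\,a(w)\cdot w=\ell_w(\rho w)\le0$ gives $a(w)=0$. So the mechanism is tight. Conversely, in a tight mechanism all bundle types pay $q$, and each of~\eqref{eq:lottery}, \eqref{eq:bundle}, \eqref{eq:top} and~\eqref{eq:low} is an equality. Its revenue is therefore $R_h$.
\end{proof}

\subsection{Encoding a Polytope}\label{sec:encoding}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Add a large multiple of the first equation to the others, and then divide the whole system by a large number. We may then assume that all entries of $A$ and $b$ are positive and that their total sum is at most $1$. Let $n=d+1$, and for $1\le j\le m$ let $\omega_j(x)=\min\{x,x_j\}-x_0$, which takes values in $[0,1]$ for $x\ge x_0$. Define
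\begin{equation}\label{eq:encoding}
h_k=\frac{k+\Delta\sum_jA_{jk}\,\omega_j}{n+1}\quad(k<n),\qquad h_n=\frac{n-\Delta\sum_jb_j\,\omega_j}{n+1}.
\end{equation}
The values of these functions at $x_0,\dots,x_m$ form a nearly uniform array.

The functions $h_1,\dots,h_{n-1}$ are concave, so $g_1,\dots,g_{n-1}$ are concave for every $\xi$. The functions $1,\omega_1,\dots,\omega_m$ are linearly independent. Hence $g_n$ is constant if and only if
\[
\sum_{k<n}A_{jk}\xi_k=b_j\xi_n\qquad(1\le j\le m).
\]
The first of these equations says that $\xi_n=1/2$. Therefore $\Xi(h)=\{\frac12(\zeta,1):\zeta\in Q\}$. By Lemmas~\ref{lem:tight}--\ref{lem:dual}, $F=F_h$ and $R=R_h$ have the required properties, with $\zeta_k=2(B_k-B_{k-1})$.

Apart from elementary arithmetic, the construction only solves the linear system~\eqref{eq:balance}, \eqref{eq:sigma}. This can be done in strongly polynomial time~\cite{Edmonds} and in NC~\cite{Csanky}.
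\end{proof}

\section{Computational Complexity}\label{sec:complexity}

In this section distributions are listed explicitly by rational numbers, and P-hardness is with respect to NC reductions.

\begin{corollary}[Optimal Revenue]\label{cor:lp}
For two i.i.d.\ regular goods, deciding whether $\rev(F)\ge R$ is P-complete. There is a strongly polynomial algorithm for computing $\rev(F)$ if and only if there is one for linear programming.
\end{corollary}
\begin{proof}
The revenue is the value of a linear program of polynomial size. Conversely, it is P-complete to decide whether an integer system $A\zeta=b$, $\zeta\ge0$ in $d$ variables is feasible~\cite{DLR}. A strongly polynomial feasibility test also yields a strongly polynomial algorithm for linear programming~\cite[Sect.~10.4]{Schrijver}. By Cramer's rule, a feasible system has a solution with $\sum_k\zeta_k\le d\,(1+\|b\|_1)\prod_k(1+\|A_{\cdot k}\|_1)$. Adding this constraint with a slack variable and rescaling gives a system of the form~\eqref{eq:Q}, to which Theorem~\ref{th:main} applies.
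\end{proof}

\begin{corollary}[Pure Bundling]\label{cor:bundling}
For two i.i.d.\ regular goods, deciding whether pure bundling is optimal is P-complete. Deciding whether some deterministic mechanism is optimal is P-hard.
\end{corollary}
\begin{proof}
The first problem is in P, since we can compare $\rev(F)$ with the revenue of the best bundle price. For hardness, add a zero column in front of $A$ before applying~\eqref{eq:encoding}. Now $n=d+2$, the function $h_1$ is constant, and $\Xi(h)$ consists of the probability vectors with $\sum_{k=1}^dA_{jk}\xi_{k+1}=b_j\xi_n$ for all $j$. It contains $\xi^0=(1,0,\dots,0)$, and $M_{\xi^0}$ is pure bundling. It contains another point if and only if $Q\ne\emptyset$. Any other point has $0<\xi_n\le1/2$, so its mechanism is randomized, and its bundle price $S+\eta\sum_k\xi_kh_{k,0}$ is higher than that of $M_{\xi^0}$.

Add mass $\varepsilon$ to the atom $y_{n,0}$ and renormalize. The polyhedron of mechanisms does not change, and its vertices have polynomial bit size. For both distributions the optimal set is bounded, so it is the convex hull of the optimal vertices. Hence for $\varepsilon=2^{-\mathrm{poly}}$ every mechanism that is optimal after the change was optimal before it. The distribution also remains regular, since the inequalities of Lemma~\ref{lem:regular} are strict.

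Every type with a coordinate $y_{n,0}$ is a bundle type. So, before renormalization, the new revenue of $M_\xi$ is $R_h$ plus $2\varepsilon+\varepsilon^2$ times its bundle price. If $Q=\emptyset$, pure bundling is therefore optimal. If $Q\ne\emptyset$, every optimal mechanism is randomized.
\end{proof}

\begin{corollary}[Menu Size]\label{cor:menu}
For two i.i.d.\ regular goods, it is NP-complete to decide, given $F$ and $L$, whether some optimal mechanism has menu size at most $L$. In particular, computing the best menu of a given size is NP-hard.
\end{corollary}
\begin{proof}
For membership in NP, guess which types share an entry and solve the resulting linear program. For hardness we use exact cover by $3$-sets~\cite{GJ}. Given $d$ triples on $3s$ elements, let $Q$ consist of the probability vectors on the triples that cover each element with total weight $1/s$. If $Q=\emptyset$, which we can test, there is no exact cover. Otherwise, $Q$ has a point with at most $s$ nonzero coordinates if and only if there is an exact cover.

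In~\eqref{eq:encoding} all $A_{jk}$ are positive. So for $l<n$ with $B_l>0$, the slopes $g_l'(x_0)>\dots>g_l'(x_m)=0$ are distinct, and level $l$ contributes $2m+1$ entries, mirror images included. Two levels give the same entries if their values $B_l$ are equal, and disjoint sets of entries otherwise. Counting the bundle, the optimal mechanism that corresponds to $\zeta$ has menu size $(2m+1)\,|\mathrm{supp}\,\zeta|+1$. Take $L=(2m+1)s+1$.
\end{proof}

\section{Closed-Form Solutions}

To rule out a closed form we must say what one is. A \emph{circuit} takes as inputs the $N$ atoms of a distribution and their probabilities. It may use real constants, the binary operations $+,-,\times,\div$ (with $a\div0=0$), and selection gates, which on input $(a,a',a'')$ return $a'$ if $a\ge0$ and $a''$ otherwise. Its size counts all gates, including the inputs.

A sum or a maximum of polynomially many terms has polynomial size and depth $O(\log N)$. So does the inversion of a monotone piecewise linear function. So does ironing, because the slopes of a concave envelope are minima of maxima of difference quotients. Any bounded nesting of these operations is therefore a circuit of polynomial size and depth $O(\log N)$. This includes Myerson's virtual values, ironed or not, and the optimal revenue for one good.

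\begin{theorem}\label{th:depth}
For infinitely many $N$, every circuit of size $Z$ and depth $D$ that outputs $\rev(F)$ for all regular $F$ with $N$ atoms satisfies
\[
D\,(D+\log Z)=\Omega(\sqrt N).
\]
In particular, circuits of polynomial size need depth $\Omega(N^{1/4})$.
\end{theorem}

The revenue of a given mechanism is a sum, so the same depth bound holds for circuits that output an optimal mechanism. The proof combines Theorem~\ref{th:main} with two known ideas: parametric linear programs can have exponentially many breakpoints~\cite{Murty}, and shallow circuits cannot~\cite{Mulmuley}.

\begin{proof}
Let $\Theta(s)=\min\{2s,2-2s\}$, and fix an integer $j$. For a parameter $s_0=\tau\in[0,1]$, consider the linear program
\[
\max\ \sum_{i=1}^j4^{-i}s_i\qquad\text{subject to}\qquad0\le s_i\le\Theta(s_{i-1})\quad(1\le i\le j).
\]
Its value is $W_0(\tau)$, where $W_j=0$ and $W_{i-1}(s)=\frac14\max_{0\le s'\le\Theta(s)}(s'+W_i(s'))$. If $W_i$ has Lipschitz constant less than $1$, then this maximum is attained only at $s'=\Theta(s)$, and $W_{i-1}$ again has Lipschitz constant less than $1$. So the unique optimum has $s_j=\Theta^j(\tau)$, the $j$-th iterate.

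Form the system that consists of the primal constraints, the dual constraints, equality of the two objectives, and $s_j\ge1/2$. It is feasible exactly on the set $E=\{\tau:\Theta^j(\tau)\ge1/2\}$, which is a union of $2^{j-1}$ disjoint closed intervals of positive length. The dual polyhedron does not depend on $\tau$, so whenever the system is feasible it has a solution bounded independently of $\tau$. We can therefore write it in the form~\eqref{eq:Q}, with $m,d=O(j)$ and with data that are affine in $\tau$.

Apply the construction of Sect.~\ref{sec:encoding}, with normalizing constants that do not depend on $\tau$. We get regular distributions $F_\tau$ with $N=O(j^2)$ atoms, and numbers $R_\tau$, such that $\rev(F_\tau)=R_\tau$ exactly on $E$. The array is affine in $\tau$. By Cramer's rule for~\eqref{eq:balance} and~\eqref{eq:sigma}, the atoms, their probabilities and $R_\tau$ are rational functions of $\tau$ of degree $O(N)$.

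Add a last gate that subtracts $R_\tau$ from the output, and process the circuit level by level. We maintain a partition of $[0,1]$, up to finitely many points, into open intervals on which every processed gate is a rational function of $\tau$ with constant sign (possibly zero). On such an interval, each gate of the next level is a rational function as well. Degrees at most double from one level to the next, so they stay below $O(2^DN)$. Cutting at the zeros of those new gates that do not vanish identically splits the interval into $O(2^DNZ)$ pieces. In the end there are at most $O(2^DNZ)^{D+2}$ intervals, and each lies inside $E$ or outside it. So there are at least $2^{j-1}$ of them. Taking logarithms and using $Z\ge N$ proves the theorem.
\end{proof}

\section{Continuous Distributions}

The exact solutions of~\cite{GK} concern absolutely continuous positive densities on $[0,1]$. Hardness carries over to that model.

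\begin{corollary}
Given a continuous, positive, piecewise linear density on $[0,1]$ and an integer $L$ in unary, it is P-hard to compute the optimal revenue for two i.i.d.\ goods to within $2^{-L}$.
\end{corollary}
\begin{proof}
In Theorem~\ref{th:main}, $R$ and $\rev(F)$ are rationals of polynomial bit size. So they are either equal or at least $2^{-\mathrm{poly}}$ apart. Scale $F$ into $(0,1)$, replace each atom by a triangular bump of width $\varepsilon$, and mix in the uniform distribution with weight $\varepsilon$. By~\cite{HN25} the revenue changes by $O(\sqrt\varepsilon)$. Take $\varepsilon=2^{-\mathrm{poly}}$.
\end{proof}

So far we have used arrays that are nearly uniform. General arrays let us prescribe the shape of the optimal mechanism. For densities, mechanisms are defined on all of $[0,1]^2$, and optimal ones exist~\cite{HN26}.

\begin{theorem}\label{th:smooth}
Let $\varphi$ be a continuous convex function on $[0,1]^2$, and let $\varepsilon>0$. There are a positive $C^\infty$ density on $[0,1]$, an injective affine map $\Psi:[0,1]^2\to[0,1]^2$, a number $\alpha>0$ and an affine function $\ell$ with the following property. For two i.i.d.\ goods with this density, the utility function $u$ of every optimal mechanism satisfies
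\[
\left|\alpha\,u(\Psi(s,\tau))-\ell(s,\tau)-\varphi(s,\tau)\right|\le\varepsilon\qquad\text{for all }(s,\tau)\in[0,1]^2.
\]
\end{theorem}
\begin{proof}
It is enough to achieve an error that is a constant multiple of $\varepsilon$. By uniform approximation we may assume that $\varphi$ is smooth and strongly convex on $\R^2$. Let
\[
w(s,\beta)=\max_{\tau\in\R}\left(\beta\tau-\varphi(s,\tau)\right).
\]
This function is strictly concave in $s$ and strictly convex in $\beta$. On the unit square we have $\varphi(s,\tau)=\max_{\beta\in I}(\beta\tau-w(s,\beta))$ for some bounded interval $I$. Subtracting a large multiple of $s$ from $\varphi$, which only changes $\ell$, we may assume that $w$ is strictly increasing in $s$ on $[0,1]\times I$.

\emph{The array.} Take equally spaced points $\beta_l=\beta_0+l\theta$, $1\le l\le n-1$, that span $I$. Take $m\ge n$, and put $s_r=(r-1)/(m-1)$ and $W_{l,r}=w(s_r,\beta_l)$ for $1\le r\le m$. Perturb these numbers slightly, so that the vectors $W_1,\dots,W_{n-1}$ and $(1,\dots,1)$ are linearly independent in $\R^m$. This preserves strict monotonicity and concavity in $r$, and strict convexity in $l$. Interpolate linearly in $s$. For large $n$ and $m$, the function
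\[
\tilde\varphi(s,\tau)=\max_{1\le l<n}\left(\beta_l\tau-W_l(s)\right)
\]
is within $\varepsilon$ of $\varphi$ on the unit square.

Put $G_{0,r}=G_{n,r}=0$ for all $r$. For $1\le l<n$ put $G_{l,r}=W_{l,r}-C$ if $r\ge1$, and $G_{l,0}=G_{l,1}-C$. Let $H_{k,r}=G_{k,r}-G_{k-1,r}$. If $C$ is large, then $H_{k,r}$ is strictly increasing in $k$, with $H_{1,r}<0$ and $\theta<H_{n,r}\le H_{n,0}$. Moreover, each $G_l$ is then concave and nondecreasing as a function of $x_r$. With $J=\max|H_{k,r}|$, the numbers $h_{k,r}=(H_{k,r}+J)/(2J)$ form an array.

The uniform vector $\xi=(1/n,\dots,1/n)$ has $g_l=(G_l+lJ)/(2Jn)$, so it belongs to $\Xi(h)$. Conversely, for any $\xi\in\Xi(h)$ the function $\sum_{l<n}(\xi_l-\xi_{l+1})G_l$ is constant, and linear independence forces $\xi$ to be uniform. By Lemmas~\ref{lem:tight} and~\ref{lem:dual}, $M_\xi$ is the unique optimal mechanism for $F_h$.

Define $\Psi(s,\tau)=(x,y)$ by
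\[
x=x_1+s(x_m-x_1),\qquad x+y=S+\eta\,\frac{\theta\tau+J}{2J}.
\]
Since $H_{1,r}<\theta\tau<H_{n,r}$, the image of the unit square is covered by cells. There~\eqref{eq:envelope} gives
\[
\frac{2Jn}{\eta}\,u_\xi(\Psi(s,\tau))=\max_{1\le l<n}\left(l\theta\tau-G_l(s)\right)=\tilde\varphi(s,\tau)+C-\beta_0\tau .
\]

\emph{Smoothing.} Scale everything into $(0,1)$, and let $f_1,f_2,\dots$ be positive smooth densities that converge weakly to $F_h$. Let $u_i$ be the utility function of any optimal mechanism for $f_i$. It is convex and $1$-Lipschitz in each variable, and it vanishes at the origin, since otherwise all prices could be raised. Let $u$ be the uniform limit of a subsequence.

At each type $z$ of $F_h$, choose the subgradient $a(z)\in[0,1]^2$ of $u$ that maximizes $p(z)=a(z)\cdot z-u(z)$. This defines a mechanism for $F_h$. If $z_i\to z$, then every limit of subgradients of $u_i$ at $z_i$ is a subgradient of $u$ at $z$. So the payments satisfy $\limsup p_i(z_i)\le p(z)$ along the subsequence. They are also bounded, so the revenue of $(a,p)$ is at least $\lim\rev(f_i)$, which equals $\rev(F_h)$ by~\cite{HN25}. Hence $(a,p)=M_\xi$.

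On the cell of $z_{l,r}$ we have $u\ge\ell_{l,r}$, because $\ell_{l,r}$ supports $u$. We also have $u\le\ell_{l,r}$, by convexity and equality at the four corners. So $u=u_\xi$ on the image of $\Psi$. This holds for every choice of optimal mechanisms and every convergent subsequence. Therefore $f_i$ has the required property for all large $i$.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:regular}}\label{app:regular}

Write $T(v)=1-F_h(v)$ and $\iota(v)=(v^+-v)T(v)/f(v)$, with $\iota=0$ at the largest atom. We must show that $\iota(v^+)-\iota(v)<v^+-v$ for all consecutive atoms. By~\eqref{eq:visits},
\begin{equation}\label{eq:iota}
\iota(y_{k,r})=T(y_{k,r})\,f(x_r)\,\Gamma_{k,r}/V_{k,r}\qquad(k<n).
\end{equation}
Let $T_0=0.9988$. We have $T(v)=T_0+O(m\Delta)$ for the atoms $v<y_{n,1}$, and $T(v)=0.7988+O(m\Delta)$ for $y_{n,1}\le v<y_{n,0}$. This gives the following values of $\iota$, up to an additive error $O(m\Delta)=O(c/m)$.
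\begin{center}
\begin{tabular}{ll}
group of atoms & $\iota$\\ \hline
$x_0$ & $T_0/0.0012>832$\\
$x_1,\dots,x_m$ & $400\,T_0$\\
$y_{1,r},\dots,y_{n-1,r}$, for $r\ge1$ & $100\,T_0\,(1+r/m)$\\
$y_{n,r}$, for $r\ge2$ & $100\,T_0\,(1+(r-\frac12)/m)$\\
$y_{n,1}$ & $0.7988/0.2=3.994$\\
$y_{1,0},\dots,y_{n-1,0}$ & $\iota^*=0.7988\cdot0.0012\cdot2000/\sigma^*\in(3.83,3.84)$\\
$y_{n,0}$ & $0$
\end{tabular}
\end{center}
Going through the atoms in increasing order, the tabulated value drops by at least $0.15/m$ from each group to the next. So it remains to compare consecutive atoms within a group.

\emph{The atoms $x_1,\dots,x_m$.} Their masses are equal, the gaps that follow them are $\Delta+O(\eta)$, and $T$ decreases. Hence $\iota(x_{r+1})-\iota(x_r)\le O(\eta/\Delta)<\Delta$.

For the clusters, put $\delta=\eta/(n+1)$ and let $k\le n-2$. Since the array is nearly uniform, $|z_{k,r}|=S+k\delta+O(\delta\Delta)$ and $\delta_{k,r}=\delta(1+O(\Delta))$. By~\eqref{eq:nu},
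\[
\Gamma_{k,r}=S+(k+1)\delta+\lambda_{k,r}\delta+O\bigl(\delta\Delta(1+\lambda_{k,r})\bigr),
\]
and likewise with $k+1$ in place of $k$. The number $\lambda_{k,r}$ does not depend on $k$ if $r<m$, and $\lambda_{k+1,m}-\lambda_{k,m}=O(\delta/\Delta^2)=O(\Delta)$. So $\Gamma_{k+1,r}-\Gamma_{k,r}$ is $O(\delta)$ for $r\ge1$, and is $\delta+O(\delta\Delta)$ for $r=0$. Furthermore, up to factors $1+O(m\Delta)$,
\[
\pi(z_{k,r})\approx\frac{\sigma_r\delta}{S},\qquad 2\lambda_{k,0}\approx999,\qquad 2\lambda_{k,r}\approx1+2\lambda_{k,r}\approx\frac{1000}{\Delta}\quad(r\ge1),
\]
again also for $k+1$.

\emph{The clusters with $r\ge1$.} By~\eqref{eq:balance},
\[
V_{k+1,r}-V_{k,r}\ge\left[\lambda_{k,r-1}\pi(z_{k,r-1})+\lambda_{k+1,r-1}\pi(z_{k+1,r-1})\right]-(1+2\lambda_{k,r})\pi(z_{k,r}).
\]
Up to factors $1+O(m\Delta)$, the subtracted term is $\sigma_r\delta/(2\Delta)$. To the same accuracy, the ratio of the bracket to this term is $\sigma_{r-1}/\sigma_r\ge1+1/(2m)$ for $r\ge2$, and $0.999\,\sigma_0\Delta/\sigma_1>9$ for $r=1$. Since $m\Delta=c/m$, it follows that
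\[
V_{k+1,r}/V_{k,r}\ge1+\frac{\delta}{8m\Delta}.
\]
For small $c$ this exceeds $\Gamma_{k+1,r}/\Gamma_{k,r}=1+O(\delta)$. As $T$ decreases, \eqref{eq:iota} gives $\iota(y_{k+1,r})<\iota(y_{k,r})$.

\emph{The cluster with $r=0$.} Here no mass arrives from the side, so
\[
\frac{V_{k+1,0}}{V_{k,0}}=1-\frac{(1+2\lambda_{k,0})\delta_{k,0}}{\Gamma_{k,0}}=1-\frac\delta2+O(m\Delta\delta).
\]
By the definition of $\iota$, we also have $T(y_{k,0})/T(y_{k+1,0})=1+\delta_{k+1,0}/\iota(y_{k+1,0})$. Substituting into~\eqref{eq:iota},
\[
\iota(y_{k+1,0})-\iota(y_{k,0})=\delta\left(-1+\frac{\iota^*}{2000}+\frac{\iota^*}{2}+O(m\Delta)\right)<0.95\,\delta<\delta_{k,0}.
\]
This completes the proof. \qed

\end{document}
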